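\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcounter{thmcounter}
\numberwithin{thmcounter}{section}
\numberwithin{equation}{thmcounter}

\newtheorem{theorem}[thmcounter]{Theorem}
\newtheorem{proposition}[thmcounter]{Proposition}
\newtheorem{lemma}[thmcounter]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thmcounter]{Definition}
\newtheorem{example}[thmcounter]{Example}
\newtheorem{remark}[thmcounter]{Remark}
\newtheorem{question}[thmcounter]{Question}

\newtheoremstyle{claim}{9pt}{3pt}{}{\parindent}{\bf}{.}{1em}{}
\theoremstyle{claim}
\newtheorem{claim}[equation]{Claim}

\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\mf}[1]{\mathfrak{#1}}

\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
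\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Rigid modules of finite length]{A note on rigid modules of finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated module is rigid if all of its self-extensions split. We show that a nonzero rigid module over a Noetherian domain need not be faithful, and can even have finite length. The examples come from a formula for the Ext modules of certain finite length modules over subrings of Segre products. We apply it to a projected cone over an abelian surface, which turns out to carry infinitely many indecomposable rigid modules of finite length. We then obtain nonzero rigid modules of finite length on an integral affine curve and over Gorenstein local domains of every positive dimension.
\end{abstract}

\maketitle

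\section{Introduction}

\noindent A finitely generated module $M$ over a commutative Noetherian ring $R$ is called {\em rigid} if $\Ext^1_R(M,M)=0$. Over a regular local ring every rigid module is free. This is a theorem of Jothilingam \cite{Jot}, which rests on the work of Auslander \cite{Aus} and Lichtenbaum \cite{Lic}. For singular rings the main prediction was the conjecture of Huneke-Wiegand \cite{HW} that torsion-free rigid modules over a one-dimensional Gorenstein local domain are free (see \cite{HIW} and \cite{CCMT} for cases in which it holds). It was recently disproved by Pham \cite{Pha} and by Christensen-Gerko-Iyengar \cite{CGI}. For the parallel problem over Artinian rings we refer to Lindo \cite{Lin} and B\"ohmler-Marczinzik \cite{BM}. In this paper $k$ denotes an {\em algebraically closed} field of any characteristic, and unadorned tensor products are taken over $k$.

The rigid modules of \cite{Pha} and \cite{CGI} are nonzero ideals. Like free modules and canonical modules, they are faithful. So they leave open a much weaker form of the theorem for regular rings: {\em is every nonzero rigid module over a Noetherian domain faithful?} After localizing at a minimal prime of the support, this asks whether every nonzero module of finite length over a local domain of positive dimension has a nonsplit self-extension. Cyclic modules always do, since $\Ext^1_R(R/I,R/I)=\Hom_R(I,R/I)$. We have no printed source for the question in exactly this form, and we know of no earlier proof or counterexample. Our first theorem answers it in the negative.

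\begin{theorem}\label{t:cone}
There is a three-dimensional graded affine domain $T$ over $k$, nonsingular away from its vertex, and there are indecomposable $T$-modules $M_1,M_2,\dots$ of finite and strictly increasing lengths such that
$$\Ext^1_T(M_i,M_j)=0\quad\mbox{for all } i,j.$$
\end{theorem}

\noindent The normalization of $T$ is the coordinate ring of a cone over an abelian surface, and $T$ differs from it only in degree one. The proof reduces the vanishing of $\Ext^1$ to an equality $I\cap J=IJ$ between two ideals of $T$, see Theorem \ref{t:criterion}. That equality is then obtained by a general choice of the degree one part of $T$.

Rigidity of a module of finite length survives tensor products and passage to any quotient ring that still acts on it. This allows us to change the dimension and to improve the ring.

\begin{theorem}\label{t:cm}
For every $d\geq 1$ there is a Cohen-Macaulay affine domain over $k$ of dimension $d$ that has a nonzero rigid module of finite length. For $d=1$ it can be taken to be the coordinate ring of a rational curve with a single singular point.
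\end{theorem}

Our last theorem treats the class of rings in which the problem of rigid modules is usually posed.

\begin{theorem}\label{t:gor}
For every $d\geq 1$, a nonzero rigid module of finite length exists over
\begin{itemize}
\item[(1)] some Gorenstein local ring of dimension $d$, essentially of finite type over $k$;
\item[(2)] some Gorenstein local domain of dimension $d$ with residue field $k$, which can be taken to be factorial if $d\geq 2$.
\end{itemize}
\end{theorem}

\noindent For $d=1$, part (2) implies the failure of the Huneke-Wiegand conjecture, because the first syzygy of such a module is rigid and not free, see Proposition \ref{p:syz}. Our proofs do not use the earlier counterexamples. The theorem has two limitations. The rings in (1) are not claimed to be reduced, and those in (2) are not claimed to be excellent. Also, we do not decide the case of complete intersections, see Question \ref{q:ci}.

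\section{Extensions over subrings of Segre products}

\noindent In this section $G$ is a finite abelian group and $\Gamma=\nZ\times G$. For $\alpha=(n,\gamma)\in\Gamma$ we put $|\alpha|=n$, and we call $|\alpha|$ the {\em total degree} of an element of degree $\alpha$. We fix two $\Gamma$-graded affine $k$-algebras
$$U=\bigoplus_{\alpha\in\Gamma}U_\alpha,\qquad V=\bigoplus_{\alpha\in\Gamma}V_\alpha .$$
Both are assumed to be Cohen-Macaulay domains of dimension at least two, generated over $k$ by homogeneous elements of total degree one. Their homogeneous maximal ideals $U_+$ and $V_+$ are called the vertices. The {\em Segre product} of $U$ and $V$ is the subring
$$U\# V:=\bigoplus_{\alpha\in\Gamma}U_\alpha\otimes V_\alpha\ \subseteq\ A:=U\otimes V,$$
graded by placing $U_\alpha\otimes V_\alpha$ in degree $\alpha$. We let $T$ be a finitely generated graded $k$-subalgebra of $U\# V$. A star denotes the $k$-dual.

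\begin{definition}
For $w\in\Gamma$ we set
$$L_w:=\bigoplus_{\alpha\in\Gamma}U_\alpha\otimes V_{w-\alpha}^*,$$
with the summand indexed by $\alpha$ placed in degree $\alpha$. An element $u\otimes v\in U_\delta\otimes V_\delta$ acts on the first factor by multiplication by $u$, and on the second factor by the transpose of multiplication by $v$. This makes $L_w$ a graded module over $U\# V$, and hence over $T$.
\end{definition}

\begin{remark}\label{r:def}
(1) Only summands with $0\leq|\alpha|\leq|w|$ can be nonzero. Thus $L_w$ has finite length, and it is annihilated by the elements of $T$ of total degree greater than $|w|$.

(2) Modules of this shape are not new. They appear in the formula of Goto-Watanabe \cite{GW} for the local cohomology of Segre products. When $U$ and $V$ are polynomial rings, they underlie finite-dimensional modules over the rings of invariant differential operators studied by Musson-Van den Bergh \cite{MV}.
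\end{remark}

To compute extensions between the $L_w$ we use the bar complex $K_\bullet$ of the pair of $T$-modules $(A,A)$. Its terms are
$$K_i=A\otimes T^{\otimes i}\otimes A=(U\otimes V)\otimes T^{\otimes i}\otimes (U\otimes V),$$
its differential is the alternating sum of the products of adjacent factors, and $H_0(K_\bullet)=A\otimes_TA$. We view $K_\bullet$ as a complex of modules over the Cohen-Macaulay domain
$$P:=V\otimes U,$$
where $V$ acts on the {\em first} copy of $A$ and $U$ acts on the {\em last} copy. Then $K_i$ is the free $P$-module on the vector space $U\otimes T^{\otimes i}\otimes V$ formed by the remaining factors. For $\delta\in\Gamma$, let $K^\delta_i$ be the free submodule on
$$\bigoplus_{\alpha+\tau_1+\cdots+\tau_i+\beta=\delta}U_\alpha\otimes T_{\tau_1}\otimes\cdots\otimes T_{\tau_i}\otimes V_\beta .$$
It has finite rank. Because $T_\tau\subseteq U_\tau\otimes V_\tau$, the differential preserves $\delta$. Hence $K_\bullet=\bigoplus_\delta K^\delta_\bullet$ as complexes of $P$-modules.

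We need one more grading. Give $U_\alpha$ the {\em weight} $\alpha$ and $V_\beta$ the weight $-\beta$, so that $T\subseteq A$ has weight zero. The weights of the first and the last copy of $A$ define a $\Gamma\times\Gamma$-grading on each $K^\delta_\bullet$, which we call the {\em biweight}. It is compatible with the grading of $P$ in which $V_\beta\otimes U_\alpha$ has biweight $(-\beta,\alpha)$.

\begin{proposition}\label{p:formula}
For all $w,w'\in\Gamma$ and $i\geq 0$ there is an isomorphism of vector spaces
$$\Ext^i_T(L_w,L_{w'})\cong\bigoplus_{\delta\in\Gamma}H^i\big(\Hom_P(K^\delta_\bullet,P)\big)_{(-w,w')},$$
where the subscript is the biweight. The summand indexed by $\delta$ is the part of degree $w'-\delta$ of the left side.
\end{proposition}

\begin{proof}
Let $U^\vee=\bigoplus U_\alpha^*$, $V^\vee=\bigoplus V_\beta^*$ and $P^\vee=V^\vee\otimes U^\vee$ be the graded duals. Thus $U_\alpha^*$ has weight $-\alpha$ and $V_\beta^*$ has weight $\beta$. Decomposing by weights gives isomorphisms of $T$-modules
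$$A\otimes_VV^\vee=U\otimes V^\vee=\bigoplus_wL_w,\qquad U^\vee\otimes_UA=U^\vee\otimes V=\bigoplus_{w'}L_{w'}^*,$$
where $L_w$ has weight $w$ and $L_{w'}^*=\bigoplus_\beta U^*_{w'-\beta}\otimes V_\beta$ has weight $-w'$. Now
$$K_\bullet\otimes_PP^\vee=(U\otimes V^\vee)\otimes T^{\otimes\bullet}\otimes(U^\vee\otimes V)$$
is the bar complex of these two modules. Taking its part of biweight $(w,-w')$, we get
$$\Tor_i^T(L_w,L_{w'}^*)=\bigoplus_\delta H_i(K^\delta_\bullet\otimes_PP^\vee)_{(w,-w')}.$$
The left side is finite-dimensional, and its $k$-dual is $\Ext^i_T(L_w,L_{w'})$. On the right, each $K^\delta_i$ is free of finite rank, so $K^\delta_\bullet\otimes_PP^\vee$ is the graded dual of $\Hom_P(K^\delta_\bullet,P)$. Dualizing gives the isomorphism. For the last statement, note that $U^*_{w'-\beta}\otimes V_\beta$ is dual to the part of degree $w'-\beta$ of $L_{w'}$. Hence the summand indexed by $\delta$ consists of classes of degree $(w'-\beta)-(\alpha+\tau_1+\cdots+\tau_i)=w'-\delta$.
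\end{proof}

Let $x\in\Spec U$ and $y\in\Spec V$ be closed points. Evaluation gives degree-preserving ring homomorphisms
$$\varphi_x:T\longrightarrow V,\quad u\otimes v\mapsto u(x)v,\qquad\mbox{and}\qquad\psi_y:T\longrightarrow U,\quad u\otimes v\mapsto v(y)u.$$
We write $I_x=\ker\varphi_x$ and $J_y=\ker\psi_y$. The pair $(x,y)$ is called {\em admissible} if neither $x$ nor $y$ is the vertex.

\begin{theorem}\label{t:criterion}
Assume the following.
\begin{itemize}
\item[(1)] If $|\delta|\geq 2$, then $T_\delta=U_\delta\otimes V_\delta$, and each of $U_\delta$ and $V_\delta$ has the vertex as its only common zero.
\item[(2)] For every admissible pair $(x,y)$, the maps $\varphi_x$ and $\psi_y$ are surjective and $I_x\cap J_y$ is zero in total degree one.
\item[(3)] For some admissible pair $(x,y)$, one has $I_x\cap J_y=I_xJ_y$.
\end{itemize}
Then there is an integer $n_0$ such that
$$\Ext^1_T(L_w,L_{w'})=0\quad\mbox{whenever } |w|,|w'|\geq n_0.$$
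Moreover, $L_w$ is nonzero and indecomposable whenever $|w|\geq 2$.
\end{theorem}

\begin{proof}
Write $H_i^\delta=H_i(K^\delta_\bullet)$. A cocycle $K_1^\delta\to P$ induces a map $H_1^\delta\to P$. If this map is zero, the cocycle factors through the image of $K_1^\delta\to K_0^\delta$, which is a first syzygy of $H_0^\delta$. So we have an exact sequence
\begin{equation}\label{eq:uct}
0\longrightarrow\Ext^1_P(H_0^\delta,P)\longrightarrow H^1\big(\Hom_P(K^\delta_\bullet,P)\big)\longrightarrow\Hom_P(H_1^\delta,P).
\end{equation}

Put $\mf{b}=V_+\otimes U_+\subseteq P$. This ideal has grade at least two, and the closed points of the open set $\Omega\subseteq \Spec P$ where it does not vanish are the admissible pairs. The fiber of $K_\bullet$ at an admissible pair is the bar complex of $U$ and $V$, viewed as $T$-modules through $\psi_y$ and $\varphi_x$. By (2) these modules are $T/J_y$ and $T/I_x$. Writing $k(x,y)$ for the residue field at the pair, we obtain
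\begin{equation}\label{eq:fiber}
H_0^\delta\otimes_Pk(x,y)=\Big(\frac{T}{I_x+J_y}\Big)_\delta,\qquad H_1\big(K^\delta_\bullet\otimes_Pk(x,y)\big)=\Big(\frac{I_x\cap J_y}{I_xJ_y}\Big)_\delta .
\end{equation}

We first show that the last term of (\ref{eq:uct}) is zero. Let $d_1$ and $d_2$ be the first two differentials of $K^\delta_\bullet$. By (3) and (\ref{eq:fiber}), the equality $\rank d_1+\rank d_2=\rank K_1^\delta$ holds at some point of $\Spec P$. Ranks do not increase under specialization and $d_1d_2=0$, so it also holds at the generic point. Thus $H_1^\delta$ is a torsion module and $\Hom_P(H_1^\delta,P)=0$ for every $\delta$.

It remains to study $H_0^\delta$. If $|\delta|\leq 0$, it is either $P$ or zero. The other degrees are covered by the following claim.

\begin{claim}\label{c:h0}
If $|\delta|\geq1$, then $H_0^\delta$ is locally free on $\Omega$. If $|\delta|\geq 2$, then $\Ext^1_P(H_0^\delta,P)=0$, and $\Hom_P(H_0^\delta,P)$ is free on one generator of biweight $(-\delta,\delta)$.
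\end{claim}

\noindent{\em Proof of claim.} Let $(x,y)$ be admissible. If $|\delta|=1$, then (2) and (\ref{eq:fiber}) show that the fiber of $H_0^\delta$ at $(x,y)$ has dimension $\dim U_\delta+\dim V_\delta-\dim T_\delta$. Suppose that $|\delta|\geq 2$. By (1), the elements vanishing at $x$ and at $y$ form hyperplanes $\mf{p}_\delta\subset U_\delta$ and $\mf{q}_\delta\subset V_\delta$, and
$$(I_x)_\delta=\mf{p}_\delta\otimes V_\delta,\qquad (J_y)_\delta=U_\delta\otimes\mf{q}_\delta.$$
So the fiber is $(U_\delta/\mf{p}_\delta)\otimes(V_\delta/\mf{q}_\delta)$, of dimension one. In both cases the dimension does not depend on $(x,y)$. As $P$ is reduced, $H_0^\delta$ is locally free on $\Omega$.

Continue to assume $|\delta|\geq 2$. Identify $A$ with $P$ by exchanging the factors. The multiplication map $A\otimes_TA\to A$ then restricts to a $P$-linear map
$$\mu_\delta:H_0^\delta\longrightarrow P.$$
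For $u\in U_\alpha$ and $v\in V_\beta$ with $\alpha+\beta=\delta$, it sends the generator $(u\otimes 1)\otimes(1\otimes v)$, of biweight $(\alpha,-\beta)$, to the element $v\otimes u$, of biweight $(-\beta,\alpha)$. So $\mu_\delta$ has biweight $(-\delta,\delta)$. Let $N$ be its kernel and $\mf{a}$ its image.

The ideal $\mf{a}$ contains $1\otimes U_\delta$ and $V_\delta\otimes 1$, so $P/\mf{a}$ has finite length by (1). Since $P$ is Cohen-Macaulay of dimension at least four, we get
$$\Hom_P(\mf{a},P)=P,\qquad\Ext^1_P(\mf{a},P)=\Ext^2_P(P/\mf{a},P)=0.$$
On $\Omega$, the map $\mu_\delta$ is a surjection between locally free modules of rank one, hence an isomorphism. Therefore a power of $\mf{b}$ annihilates $N$, and so
$$\Hom_P(N,P)=\Ext^1_P(N,P)=0.$$
Applying $\Hom_P(-,P)$ to $0\to N\to H_0^\delta\to\mf{a}\to 0$ finishes the proof of the claim.
\medskip

Combining Proposition \ref{p:formula}, the sequence (\ref{eq:uct}) and Claim \ref{c:h0}, we find
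$$\Ext^1_T(L_w,L_{w'})\cong Q_{(-w,w')},\qquad\mbox{where }Q:=\bigoplus_{|\delta|=1}\Ext^1_P(H_0^\delta,P).$$
The sum is finite, so $Q$ is generated by finitely many homogeneous elements. It vanishes on $\Omega$ by the claim, so $\mf{b}^jQ=0$ for some $j$. Since $U$ and $V$ are generated in total degree one, $V_\beta\otimes U_\alpha\subseteq\mf{b}^j$ as soon as $|\alpha|,|\beta|\geq j$. Hence $Q_{(-w,w')}=0$ when $|w|$ and $|w'|$ are both large.

Finally, let $|w|\geq 2$ and $|\epsilon|\leq 0$. Then $\delta=w-\epsilon$ has $|\delta|\geq 2$. By Proposition \ref{p:formula} and Claim \ref{c:h0}, the part of degree $\epsilon$ of $\End_T(L_w)$ is isomorphic to $V_\epsilon\otimes U_\epsilon$. This is $k$ if $\epsilon=0$ and zero otherwise. So the finite-dimensional algebra $\End_T(L_w)$ is nonnegatively graded by total degree, with $k$ in total degree zero. It is therefore a nonzero local ring, and $L_w$ is nonzero and indecomposable.
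\end{proof}

\begin{example}
Let $G$ be trivial and let $U$ and $V$ be polynomial rings in two variables, so that $T=U\# V$ is the coordinate ring of the three-dimensional quadric cone. Condition (1) holds. However, if $u$ and $v$ are nonzero linear forms vanishing at $x$ and $y$, then $u\otimes v$ lies in $I_x\cap J_y$, and so (2) and (3) fail. In the next section we remove such elements by shrinking $T$ in total degree one. The role of the group $G$ is to leave enough products in $I_xJ_y$ after this is done.
\end{example}

\section{Rigid modules on cones and curves}

\noindent In this section we construct a ring satisfying the hypotheses of Theorem \ref{t:criterion} and deduce the results stated in the introduction.

Fix an integer $r\geq 121$ that is invertible in $k$, and let $G=\nZ/r$. Let $E$ be an elliptic curve, $\sB$ a line bundle of degree four on $E$, and $\eta$ a line bundle of order exactly $r$, together with an isomorphism $\eta^{r}\cong\sO_E$. For $\alpha=(n,\gamma)\in\Gamma$ put $\sB_\alpha=\sB^n\otimes\eta^\gamma$, and define
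$$U=V=\bigoplus_{\alpha\in\Gamma}H^0(E,\sB_\alpha).$$
Thus $\dim U_\alpha=4|\alpha|$ for $|\alpha|\geq1$, and $U_\alpha=0$ if $|\alpha|\leq 0$ and $\alpha\neq0$.

We shall use the following theorem of Mumford \cite[Theorem 6]{Mum}. If $\mathscr{L}$ and $\mathscr{M}$ are line bundles on a nonsingular projective curve of genus $g$, with $\deg\mathscr{L}\geq 2g+1$ and $\deg\mathscr{M}\geq 2g$, then the multiplication map $H^0(\mathscr{L})\otimes H^0(\mathscr{M})\to H^0(\mathscr{L}\otimes\mathscr{M})$ is surjective.

The algebra $\bigoplus_\gamma\eta^\gamma$ defines a connected \'etale cover of $E$, which is again an elliptic curve. With its total degree, $U$ is the section ring of the pullback of $\sB$ to this cover. Hence $U$ is a two-dimensional normal domain, in particular Cohen-Macaulay, and it is generated in total degree one by Mumford's theorem. In the same way, $U\# V$ is the section ring of an ample line bundle on the connected \'etale cover of $E\times E$ defined by $\eta\boxtimes\eta$, which is an abelian surface. So $U\# V$ is a three-dimensional normal affine domain, nonsingular away from its vertex.

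A closed point $x$ of $\Spec U$ other than the vertex lies over a point $s\in E$, and an element of $U_\alpha$ vanishes at $x$ exactly when the corresponding section vanishes at $s$. For $s,t\in E$ and $|\alpha|\geq 1$ we write
$$\mf{p}_\alpha=H^0(E,\sB_\alpha(-s)),\quad\mf{q}_\alpha=H^0(E,\sB_\alpha(-t)),\quad \overline{I}_\alpha=\mf{p}_\alpha\otimes V_\alpha,\quad\overline{J}_\alpha=U_\alpha\otimes\mf{q}_\alpha,$$
suppressing $s$ and $t$ from the notation. The space $\overline{I}_\alpha\cap\overline{J}_\alpha=\mf{p}_\alpha\otimes\mf{q}_\alpha$ has dimension $(4|\alpha|-1)^2$. By Mumford's theorem, for $|\alpha|,|\beta|\geq 1$ we have
\begin{equation*}\tag{$*$}\label{eq:mumford}
\overline{I}_\alpha\cdot\overline{J}_\beta=(\mf{p}_\alpha U_\beta)\otimes(V_\alpha\mf{q}_\beta)=\mf{p}_{\alpha+\beta}\otimes\mf{q}_{\alpha+\beta}.
\end{equation*}

\begin{proposition}\label{p:general}
One can choose five-dimensional subspaces $W_\alpha\subseteq U_\alpha\otimes V_\alpha$, for the $r$ elements $\alpha\in\Gamma$ with $|\alpha|=1$, such that the ring
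$$T:=k\ \oplus\ \bigoplus_{|\alpha|=1}W_\alpha\ \oplus\ \bigoplus_{|\alpha|\geq 2}U_\alpha\otimes V_\alpha$$
satisfies the hypotheses of Theorem \ref{t:criterion}.
\end{proposition}

\begin{proof}
For any choice of the $W_\alpha$, this is a graded subalgebra of finite codimension in $U\# V$, so it is finitely generated. Condition (1) of the theorem holds because $\sB_\delta$ is globally generated for $|\delta|\geq1$. Since $U$ and $V$ are generated in total degree one, condition (2) amounts to the following requirements for $|\alpha|=1$:
\begin{itemize}
\item[(a)] for all $s,t\in E$, the space $W_\alpha$ maps onto each of the four-dimensional spaces $(U_\alpha\otimes V_\alpha)/\overline{I}_\alpha$ and $(U_\alpha\otimes V_\alpha)/\overline{J}_\alpha$;
\item[(b)] for all $s,t\in E$, the space $W_\alpha$ has five-dimensional image in the seven-dimensional space $(U_\alpha\otimes V_\alpha)/(\mf{p}_\alpha\otimes\mf{q}_\alpha)$.
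\end{itemize}
We regard these as conditions on five vectors spanning $W_\alpha$. They are open conditions, because $E$ is proper. The $4\times5$ matrices of rank less than four have codimension two, and each map in (a) depends on one point of $E$. The $7\times 5$ matrices of rank less than five have codimension three, and the map in (b) depends on a point of $E\times E$. By counting dimensions, five general vectors satisfy (a) and (b).

From now on we fix $s,t\in E$ and an admissible pair $(x,y)$ above them. Consider the affine space
$$\mathbb{S}=\prod_{|\alpha|=1}\Big(\overline{I}_\alpha\times\overline{J}_\alpha\times(U_\alpha\otimes V_\alpha)^3\Big).$$
A point of $\mathbb{S}$ gives five vectors for each $\alpha$. We call the first two $f_\alpha\in\overline{I}_\alpha$ and $g_\alpha\in\overline{J}_\alpha$, and we let $W_\alpha$ be the span of all five. The open subset of $\mathbb{S}$ where (a) and (b) hold is nonempty. Indeed, a five-dimensional space satisfying (a) meets each of $\overline{I}_\alpha$ and $\overline{J}_\alpha$ in a line, and by (b) the two lines are distinct. So such a space has a basis of the required form.

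\begin{claim}\label{c:span}
At a general point of $\mathbb{S}$ the following hold.
\begin{itemize}
\item[(i)] If $|\delta|=2$, the $r$ products $f_\alpha g_{\delta-\alpha}$ with $|\alpha|=1$ span $\mf{p}_\delta\otimes\mf{q}_\delta$.
\item[(ii)] If $|\delta|=3$, the $r$ subspaces $f_\alpha\overline{J}_{\delta-\alpha}$ with $|\alpha|=1$ span $\mf{p}_\delta\otimes\mf{q}_\delta$.
\end{itemize}
\end{claim}

\noindent{\em Proof of claim.} These are finitely many open conditions, one for each $\delta$, so it is enough to satisfy them one at a time. Let $|\delta|=2$. As $\alpha$ varies, the pairs $(f_\alpha,g_{\delta-\alpha})$ have no coordinate of $\mathbb{S}$ in common, and we may choose them one after another. By (\ref{eq:mumford}), the possible values of $f_\alpha g_{\delta-\alpha}$ span $\mf{p}_\delta\otimes\mf{q}_\delta$. So while the products already chosen span a proper subspace, the next one can be chosen outside of it. Since $\dim\mf{p}_\delta\otimes\mf{q}_\delta=49\leq r$, this proves (i). Let $|\delta|=3$. Again by (\ref{eq:mumford}), for any proper subspace of $\mf{p}_\delta\otimes\mf{q}_\delta$ there is an $f_\alpha$ such that $f_\alpha\overline{J}_{\delta-\alpha}$ is not contained in it. Since $\dim\mf{p}_\delta\otimes\mf{q}_\delta=121\leq r$, the same procedure proves (ii).
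\medskip

Choose a point of $\mathbb{S}$ at which (a), (b), (i) and (ii) all hold, and write $I=I_x$ and $J=J_y$. We check condition (3). The ideal $I\cap J$ vanishes in total degree at most one, by (b). For $|\delta|\geq 2$ we have
$$I_\delta=\overline{I}_\delta,\qquad J_\delta=\overline{J}_\delta,\qquad (I\cap J)_\delta=\mf{p}_\delta\otimes\mf{q}_\delta.$$
As $f_\alpha\in I$ and $g_\alpha\in J$, Claim \ref{c:span} gives $(I\cap J)_\delta\subseteq IJ$ for $|\delta|=2$ and $|\delta|=3$. If $|\delta|\geq 4$, write $\delta=\alpha+\beta$ with $|\alpha|,|\beta|\geq 2$. Then $(I\cap J)_\delta=I_\alpha J_\beta$ by (\ref{eq:mumford}). Thus $I\cap J=IJ$.
\end{proof}

\begin{remark}
The reason that a large group helps is numerical. In total degree two, $I\cap J$ has dimension $49r$, while $IJ$ is spanned by $r^2$ products. The idea of forcing a Tor module to vanish by letting products fill a small graded piece is familiar from examples over one-dimensional rings, such as the one of Constapel \cite{Con}; compare also \cite{CGI} and \cite{Pha}.
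\end{remark}

\begin{proof}[Proof of Theorem \ref{t:cone}]
Let $T$ be the ring of Proposition \ref{p:general}. It has finite codimension in $U\# V$, so the two spectra agree away from the vertices. Hence $T$ is a three-dimensional domain that is nonsingular away from its vertex. For $w=(n,0)$ with $n\geq1$, the length of $L_w$ is
$$2\cdot 4n+r\sum_{j=1}^{n-1}4j\cdot4(n-j)=8n+\frac{8r}{3}(n^3-n),$$
which increases strictly with $n$. Let $n_0\geq 2$ be as in Theorem \ref{t:criterion}. The modules $M_i:=L_{(n_0+i,0)}$ have the required properties.
\end{proof}

The other two theorems follow from Theorem \ref{t:cone} and some elementary permanence properties of rigidity.

\begin{lemma}\label{l:perm}
Let $R$ be a Noetherian ring and $L$ a rigid $R$-module supported at a single maximal ideal $\mf{m}$.
\begin{itemize}
\item[(1)] If $\mf{a}\subseteq\ann L$, then $L$ is rigid over $R/\mf{a}$.
\item[(2)] Let $R'$ be a Noetherian ring whose completion at a maximal ideal is isomorphic to the completion $\widehat{R}$ of $R$ at $\mf{m}$. Then $L$ is a rigid $R'$-module of finite length.
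\item[(3)] If $R$ is an affine $k$-algebra, then $L^{\otimes d}$ is rigid over $R^{\otimes d}$ for every $d\geq 1$.
\end{itemize}
\end{lemma}

\begin{proof}
An extension of $R/\mf{a}$-modules that splits over $R$ also splits over $R/\mf{a}$, which gives (1). A module supported at a maximal ideal is annihilated by a power of that ideal. So the modules of finite length supported at the given maximal ideals form the same category for $R$, $\widehat{R}$ and $R'$. This category is closed under extensions, which gives (2). For (3), the tensor product over $k$ of $d$ resolutions of $L$ by finite free modules is a free resolution of $L^{\otimes d}$. By the K\"unneth formula, $\Ext^1_{R^{\otimes d}}(L^{\otimes d},L^{\otimes d})$ is a direct sum of $d$ copies of $\Ext^1_R(L,L)\otimes\End_R(L)^{\otimes(d-1)}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cm}]
Let $L=L_w$ be one of the rigid $T$-modules constructed above, and put $n=|w|$. We grade $T$ by total degree. Since $T$ is a domain, the ideals of the rulings of the cone $\Spec T$ have zero intersection. The space $T_{\leq n}$ is finite-dimensional, so finitely many of these homogeneous ideals have an intersection $\mf{a}$ contained in $T_{>n}$. By Remark \ref{r:def} (1) and Lemma \ref{l:perm} (1), the module $L$ is rigid over the one-dimensional reduced ring $C=T/\mf{a}$.

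Next we replace $C$ by a domain. Let $\widehat{C}$ be its completion at the vertex. It is reduced, and its normalization is a finite $\widehat{C}$-module of the form $\prod_{i=1}^mk[[z_i]]$. So $\widehat{C}$ contains the ideal $\mf{c}=\prod_iz_i^ck[[z_i]]$ for some $c\geq1$. Choose distinct elements $a_1,\dots,a_m\in k$ and identify $z_i$ with $z-a_i$. Let $C'\subseteq k[z]$ be the preimage of the local ring $\widehat{C}/\mf{c}$ under the surjection
$$k[z]\longrightarrow\prod_{i=1}^mk[[z_i]]/(z_i^c).$$
The ring $C'$ contains $h=\prod_i(z-a_i)^c$, so it is finite over $k[h]$ and is an affine domain. It also contains the ideal $hk[z]$. Hence it has a unique maximal ideal $\mf{n}$ containing $hk[z]$, and it agrees with $k[z]$ away from $\mf{n}$. The primes of $k[z]$ over $\mf{n}$ are the ideals $(z-a_i)$. Completing the exact sequence
$$0\longrightarrow C'\longrightarrow k[z]\longrightarrow\Big(\prod_ik[[z_i]]\Big)\Big/\widehat{C}\longrightarrow 0$$
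at $\mf{n}$, we see that the completion of $C'$ at $\mf{n}$ is $\widehat{C}$. By Lemma \ref{l:perm} (2), $L$ is rigid over $C'$. The point $\mf{n}$ is singular, since over a discrete valuation ring every nonzero module of finite length has a nonsplit self-extension. This proves the case $d=1$.

In general, $C'^{\otimes d}$ is a Cohen-Macaulay ring of dimension $d$, and it is a domain because $k$ is algebraically closed. The module $L^{\otimes d}$ is rigid over it by Lemma \ref{l:perm} (3).
\end{proof}

For Theorem \ref{t:gor} we need two results on completions. Let $\widehat{R}$ be a complete Noetherian local ring containing a field. If its depth is at least one, then it is the completion of a Noetherian local domain, by Lech \cite{Lec}. If its depth is at least two, then it is the completion of a Noetherian local factorial domain, by Heitmann \cite{Hei}.

\begin{proof}[Proof of Theorem \ref{t:gor}]
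Localizing the example of Theorem \ref{t:cm}, we get a Cohen-Macaulay local domain $B$ of dimension $d+1$, essentially of finite type over $k$, with a nonzero rigid module $L$ of finite length. The canonical module of $B$ is torsion-free of rank one, so it is isomorphic to an ideal $\mf{a}$. After multiplying $\mf{a}$ by a nonzero element of $\ann L$, we may assume that $\mf{a}\subseteq\ann L$. A proper ideal isomorphic to the canonical module has height one and defines a Gorenstein ring \cite[Proposition 3.3.18]{BH}. Thus $R=B/\mf{a}$ is Gorenstein of dimension $d$, and $L$ is rigid over $R$ by Lemma \ref{l:perm} (1). This proves (1).

The completion $\widehat{R}$ contains $k$ and has depth $d$. By the results just recalled, it is the completion of a Noetherian local domain $R'$, which can be chosen factorial if $d\geq 2$. The ring $R'$ is Gorenstein of dimension $d$ with residue field $k$, because its completion is. Now (2) follows from Lemma \ref{l:perm} (2).
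\end{proof}

We close by explaining the relation to the Huneke-Wiegand conjecture.

\begin{proposition}\label{p:syz}
Let $R$ be a one-dimensional Gorenstein local domain and $L$ a nonzero rigid module of finite length. If $0\to M\to F\to L\to 0$ is exact and $F$ is free of finite rank, then $M$ is torsion-free, rigid, and not free.
\end{proposition}

\begin{proof}
As a submodule of $F$, the module $M$ is torsion-free. We have $\Ext^1_R(M,M)\cong\Ext^2_R(L,M)$, and there is an exact sequence
$$\Ext^1_R(L,L)\longrightarrow\Ext^2_R(L,M)\longrightarrow\Ext^2_R(L,F).$$
The first term is zero by assumption, and the last is zero because $R$ has injective dimension one. So $M$ is rigid. If $M$ were free, then $L$ would have projective dimension one. In that case $\Ext^1_R(L,L)\cong\Ext^1_R(L,R)\otimes_RL$, which is nonzero by Nakayama's lemma.
\end{proof}

Our construction gives no control over the number of equations of the rings, and we are not able to answer the following question. By Proposition \ref{p:syz}, an example over a one-dimensional domain would disprove the Huneke-Wiegand conjecture for complete intersections.

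\begin{question}\label{q:ci}
Can a local complete intersection of positive dimension have a nonzero rigid module of finite length?
\end{question}

\end{document}
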